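\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\cL{\mathscr{L}}
\newcommand\cH{\mathscr{H}}
\newcommand\cP{\mathscr{P}}
\newcommand\cR{\mathscr{R}}
\newcommand\cJ{\mathscr{J}}
\newcommand\cD{\mathscr{D}}
\newcommand\cE{\mathscr{E}}
\newcommand\cI{\mathscr{I}}
\newcommand\frn{\mathfrak{n}}
\newcommand\BR{\mathbb{R}}
\newcommand\BE{\mathbb{E}}
\newcommand\e{\mathrm{e}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\huR{H^1_{\cR}(M)}
\newcommand\huH{H^1_{\cH}(M)}
\newcommand\huP{H^1_{\cP}(M)}
\newcommand\nm[1]{\Vert #1\Vert_1}
\newcommand\en[1]{\Vert #1\Vert}

\begin{document}

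\title[The Fefferman--Stein theorem and volume growth]{The Fefferman--Stein theorem and volume growth\\ on cocompact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Hardy type spaces defined by the Riesz transform and by the Poisson maximal operator on a noncompact Riemannian manifold whose isometry group acts cocompactly. We prove that they agree if the volume growth is polynomial, and that they never agree if it is exponential. In particular, the Fefferman--Stein theorem holds on a noncompact homogeneous manifold if and only if the manifold has polynomial growth.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of C.~Fefferman and E.M.~Stein \cite{FS} asserts that an integrable function on $\BR^n$ has integrable Riesz transforms exactly when its Poisson maximal function, or its heat maximal function, is integrable. These conditions make sense on a complete Riemannian manifold $M$. Let $\cL$ be the positive Laplace--Beltrami operator, and write $\cR=\nabla\cL^{-1/2}$, $\cH_t=\e^{-t\cL}$ and $\cP_t=\e^{-t\cL^{1/2}}$. Set $\cH_*f=\sup_{t>0}|\cH_tf|$ and $\cP_*f=\sup_{t>0}|\cP_tf|$. Denote by $\huR$, $\huH$ and $\huP$ the spaces of all $f$ in $L^1(M)$ for which $|\cR f|$, $\cH_*f$ and $\cP_*f$, respectively, are integrable. The theorem says that
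\begin{equation}\label{f: FS}
\huR=\huH=\huP
\end{equation}
when $M=\BR^n$. We ask which property of $M$ is responsible for \eqref{f: FS}.

\medskip

On doubling manifolds with a Poincar\'e inequality, the two maximal spaces agree with the atomic space of R.R.~Coifman and G.~Weiss \cite{CW1}, and are contained in $\huR$ \cite{Ru,AMR,DKKP}; see \cite{Sa} for the boundedness of Riesz transforms on Lie groups of polynomial growth. The reverse inclusion is much harder. M.~Christ and D.~Geller \cite{CG}, building on work of A.~Uchiyama \cite{U}, proved it on stratified groups, and J.~Dziuba\'nski and K.~Jotsaroop \cite{DJ} treated the Grushin operator. At small scales there is no obstruction: the local form of \eqref{f: FS} holds on all manifolds with bounded geometry \cite{MMV2,MVe}.

A.~Martini, S.~Meda and M.~Vallarino \cite{MMV1} studied the Riesz--Hardy space on manifolds with spectral gap, and announced that different definitions of Hardy spaces may disagree on certain manifolds of exponential growth. With G.~Veronelli \cite{MMVV} they proved that $\huR\subsetneq\huP$ if $M$ has bounded geometry and spectral gap; see \cite{An} for earlier results on symmetric spaces. For a distinguished Laplacian on $\BR^2\rtimes\BR^+$, P.~Sj\"ogren and Vallarino \cite{SV} showed that the Riesz--Hardy space is larger than a natural atomic space. These results leave open whether \eqref{f: FS} fails because of the spectral gap, because of special features of the examples, or because of the growth itself. By contrast, the weak type $(1,1)$ estimate for $\cR$ does not depend on the geometry at all \cite{CJLL}.

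\medskip

In this paper $M$ is a noncompact manifold whose isometry group acts cocompactly. This class contains the noncompact homogeneous manifolds and the infinite Galois coverings of closed manifolds, so every infinite finitely generated group occurs. Our main results, Theorems~\ref{t: poly} and~\ref{t: exp}, are the following:
\begin{enumerate}
\item[(i)] \emph{if $M$ has polynomial growth, then $\huR=\huH=\huP$;}
\item[(ii)] \emph{if $M$ has exponential growth, then $\huR\neq\huP$.}
\end{enumerate}
Thus \eqref{f: FS} is equivalent to polynomial growth for homogeneous manifolds, and for coverings whose deck group is linear or elementary amenable (Corollary~\ref{c: dichotomy}). Among the noncompact Thurston geometries it holds on $\BR^3$, $S^2\times\BR$ and Nil, and it fails on the other four. Statement (ii) is new for all the manifolds without spectral gap, such as Sol and the coverings with lamplighter deck group. We do not settle the case of intermediate growth. There we prove only that \eqref{f: FS} forces Brownian motion to be diffusive (Remark~\ref{r: intermediate}).

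The proof of (ii) uses no structure theory. Assume that $\huP\subseteq\huR$. Then Brownian motion is diffusive, while exponential growth forces it to produce entropy quickly. The two facts are compatible only if the entropy is produced in rare bursts, at many scales. From the bursts we obtain a function $u$ with small gradient such that the positive part of $\cL^{1/2}u$ is concentrated and the negative part is spread thinly (Section~\ref{s: resolvent}). Random translates of such functions, multiplied together, give a nearly nonnegative martingale that is far from uniformly integrable and has a controlled Riesz transform (Section~\ref{s: exp}). This last step is modelled on S.~Kakutani's theorem \cite{Ka} and on S.~Janson's martingale counterexamples \cite{Ja}.

To prove (i) we compare $\cL^{1/2}$, in $L^1$, with the square root of a sub-Laplacian on a nilpotent group, and then apply the Christ--Geller theorem by transference (Section~\ref{s: poly}). The comparison adapts homogenisation methods of G.~Alexopoulos \cite{Al} and of M.~Kotani and T.~Sunada \cite{KS}.

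\medskip

Functions are real valued. The letters $c$ and $C$ denote positive constants whose values may change from line to line. We abbreviate $\nm{\,|\nabla v|\,}$ to $\nm{\nabla v}$.

\section{Background on cocompact manifolds and Hardy type spaces}\label{s: background}

Throughout, $M$ is a connected noncompact Riemannian manifold of dimension $n$, with distance $d$ and measure $\mu$, and \textbf{its isometry group $G$ acts cocompactly}. Then $G$ is a compactly generated Lie group that acts properly. Fix $o$ in $M$, and $R_0>1$ such that every ball of radius $R_0-1$ meets every orbit. We say that $M$ has \emph{polynomial growth} if $\mu(B_r(o))\le Cr^C$ for $r\ge1$, and \emph{exponential growth} if $\lim_{r\to\infty}r^{-1}\log\mu(B_r(o))>0$; the limit exists by cocompactness. Let $b$ be the bottom of the $L^2$ spectrum of $\cL$. We shall use the following facts.
\begin{enumerate}
\item[(a)] $M$ is complete and has infinite volume. On balls of bounded radius, elliptic estimates, Harnack inequalities and the $L^1$ Poincar\'e inequality hold uniformly with respect to the centre.
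\item[(b)] The semigroup $\{\cH_\tau\}$ is Markovian, and $\cL\cH_1$ is bounded on $L^1(M)$. Moreover (see \cite{CF,Ba} for the first and the last estimate)
\begin{gather*}
\Vert\cH_\tau f\Vert_\infty\le C\max(\tau^{-n/2},\tau^{-1/2})\nm f,\\
\nm{\nabla\cH_\tau f}\le C\max(\tau^{-1/2},1)\nm f,\qquad
|\nabla\cH_\tau v|\le \e^{C\tau}\cH_\tau|\nabla v|.
\end{gather*}
\item[(c)] If $b>0$, then $M$ has exponential growth \cite{Br}, and $\nm v\le C\nm{\nabla v}$ for all $v$ in $W^{1,1}(M)$ \cite[Proposition~2.9]{MMVV}. Furthermore, $b=0$ if and only if $G$ is amenable and unimodular \cite{SW}.
\item[(d)] Suppose that $G$ is unimodular and $R\ge R_0$. The Haar measure of the set $\{g:d(gx,z)<R\}$ is unchanged when $x$ and $z$ move in their orbits, so it is bounded above and below. Hence
\begin{equation}\label{f: orbit}
c\nm v\le\int_G\int_{B_R(gx)}|v|\wrt\mu\wrt g\le C\nm v\qquad\forall x\in M.
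\end{equation}
Set $v^\sharp(x)=\int_Gv(g^{-1}x)\wrt g$. By \eqref{f: orbit} and the parabolic Harnack inequality, there is a constant $C_\sharp$ such that
\begin{equation}\label{f: sharp}
(\cH_1|v|)^\sharp(x)\le C_\sharp\nm v\qquad\forall x\in M.
\end{equation}
\end{enumerate}

Denote by $\cD$ the space of smooth functions $v$ such that $v$ and $\cL v$ are bounded and integrable. By subordination, for $v$ in $\cD$ and $t\ge0$,
\begin{equation}\label{f: subord}
\cL^{1/2}\cP_tv=\int_0^\infty\sigma_t(\tau)\,(v-\cH_\tau v)\,\frac{\mathrm d\tau}{\tau^{3/2}},
\qquad \sigma_t(\tau)=\frac1{\sqrt{4\pi}}\Bigl(1-\frac{t^2}{2\tau}\Bigr)\e^{-t^2/4\tau}.
\end{equation}
Note that $|\sigma_t|\le1$. Subordination also gives
\begin{equation}\label{f: moment}
\nm{\cL^{1/2}v}\le C\bigl(\nm v\nm{\cL v}\bigr)^{1/2},\qquad
\nm{\cL^{j/2}\cP_tf}\le C_j\,t^{-j}\nm f .
\end{equation}
In particular $\cL^{1/2}\cH_1$ is bounded on $L^1(M)$.

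By (b) and the spectral theorem, $\Vert\nabla\cH_\tau f\Vert_\infty\le C\tau^{-3/4}\nm f$ for $\tau\ge1$. Therefore, for $f$ in $L^1(M)$,
\begin{equation}\label{f: potential}
u=\frac1{\sqrt\pi}\int_0^\infty\bigl[\cH_\tau f-\mathbf 1_{[1,\infty)}(\tau)\,\cH_\tau f(o)\bigr]\frac{\mathrm d\tau}{\sqrt\tau}
\end{equation}
is the sum of an integrable function and a Lipschitz function. The Riesz transform $\cR f$ is the distribution $\nabla u$. If $v$ is in $\cD$, then $\cR\cL^{1/2}v=\nabla v$. The spaces $\huR$ and $\huP$, with norms $\nm f+\nm{\cR f}$ and $\nm{\cP_*f}$, are Banach spaces continuously contained in $L^1(M)$. By the closed graph theorem, an inclusion between them is automatically continuous.

The following known results will be needed only in Section~\ref{s: poly}.

\begin{theorem}\label{t: known}
The following hold.
\begin{enumerate}
\item[(i)] \cite{MVe,MMV2} If $\tau_0$ is large enough, and both $f$ and $|\nabla(\tau_0+\cL)^{-1/2}f|$ are integrable, then $\sup_{0<t\le1}|\cP_tf|$ is integrable.
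\item[(ii)] \cite{Lo} A compactly generated locally compact group of polynomial growth admits a continuous proper homomorphism with cocompact image into a group $N\rtimes K$, where $N$ is a simply connected nilpotent Lie group and $K$ is a compact group of automorphisms of $N$.
\item[(iii)] \cite{CS2} If $M$ is quasi-isometric to a nilpotent Lie group, then it is doubling and satisfies the scale invariant $L^1$ Poincar\'e inequality. In that case $\huH$ and $\huP$ agree with the Coifman--Weiss space and are contained in $\huR$ \cite{Ru,AMR,DKKP}, and the heat kernel $p_\tau$ satisfies \cite{CD}
\begin{equation}\label{f: CD}
\int_{d(x,z)\ge\rho}|\nabla_xp_\tau(x,z)|\wrt\mu(x)\le C\tau^{-1/2}\e^{-c\rho^2/\tau}\qquad\forall\rho\ge0.
\end{equation}
\item[(iv)] \cite{CG,FoS} Let $Z_1,\dots,Z_q$ be a basis of the first layer of a stratified group, and $\Delta=-\sum Z_\alpha^2$. Then
\[
\Bigl\Vert\sup_{t>0}|\e^{-t\Delta^{1/2}}f|\Bigr\Vert_1\le C\Bigl(\nm f+\sum_\alpha\nm{Z_\alpha\Delta^{-1/2}f}\Bigr).
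\]
\end{enumerate}
\end{theorem}

\section{The resolvent when $\huP$ is contained in $\huR$}\label{s: resolvent}

In this section we assume that
\begin{equation}\label{f: incl}
\huP\subseteq\huR.
\end{equation}
For $r>0$ we set $\cJ_r=(1+r^2\cL)^{-1}$. This is a symmetric Markovian operator, whose kernel we denote by $J_r$.

\subsection{A multiplicative inequality}

\begin{proposition}\label{p: diffusive}
The following hold:
\begin{enumerate}
\item[(i)] $\nm{\nabla v}\le C\bigl(\nm v\nm{\cL v}\bigr)^{1/2}$ for every $v$ in $\cD$;
\item[(ii)] $\int_{d(x,z)>L}J_r(x,z)\wrt\mu(z)\le C\e^{-cL/r}$ for all $x$ in $M$ and all $r,L>0$;
\item[(iii)] $G$ is unimodular.
\end{enumerate}
\end{proposition}

\begin{proof}
First we prove (i). We have $\cP_*\cL^{1/2}v\le\int_0^\infty|\cL\cP_sv|\wrt s$, and by \eqref{f: moment} the $L^1$ norm of the integrand is at most $\min(\nm{\cL v},Cs^{-2}\nm v)$. By \eqref{f: incl}, $\nm{\nabla v}\le C\nm{\cP_*\cL^{1/2}v}$, and (i) follows.

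In particular $\nm{\nabla\cJ_r\eta}\le Cr^{-1}\nm\eta$ for $\eta$ in $C_c^\infty(M)$. Since $\nm{\cJ_r\eta}=\nm\eta$ when $\eta\ge0$, fact (c) gives $b=0$, whence (iii).

It remains to prove (ii). If $w$ is bounded and $1$-Lipschitz, then
\[
\Bigl|\int\eta\,(w-\cJ_rw)\wrt\mu\Bigr|=r^2\Bigl|\int\langle\nabla\cJ_r\eta,\nabla w\rangle\wrt\mu\Bigr|\le C_1r\nm\eta .
\]
Taking truncations of $d(x,\cdot)$ for $w$, we get $\int J_r(x,z)\,d(x,z)\wrt\mu(z)\le C_1r$. Now $J_r(x,\cdot)$ is the law of the diffusion generated by $-\cL$, started at $x$ and stopped at an independent exponential time $\zeta$ of mean $r^2$. With probability at least $3/4$ it stops within distance $4C_1r$ of $x$. Let $P(L)$ be the supremum over $x$ of the probability that it leaves $B_L(x)$ before $\zeta$. The strong Markov property gives $\frac34P(8C_1r)\le\frac14$ and $P(L+L')\le P(L)P(L')$. Hence $P(L)\le C\e^{-cL/r}$.
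\end{proof}

\subsection{Entropy}
In the rest of this section we also assume that $M$ has exponential growth. Fix $\eta$ in $C_c^\infty(M)$ with $0\le\eta\le1$ and $\nm\eta=1$. For large $t$ set
\[
h=\cJ_t\eta,\qquad Y=-\log h,\qquad m=\sqrt t .
\]
Constants will not depend on $t$. Clearly $0<h\le1$, $\nm h=1$ and $t^2\cL h=\eta-h$. On any fixed compact set $h\ge ct^{-2}$, because $h\ge ct^{-2}\int_1^2\cH_\tau\eta\wrt\tau$. Thus (a) and Proposition~\ref{p: diffusive}~(i) give
\begin{equation}\label{f: h}
|\nabla h|+|\cL h|\le Ch,\qquad \nm{\nabla h}+\nm{\cL h}\le\frac Ct,\qquad \int\eta Y\wrt\mu\le C\log t.
\end{equation}
In particular $h$ vanishes at infinity, and $Y$ is Lipschitz uniformly in $t$. By Proposition~\ref{p: diffusive}~(ii), $hY$ is integrable and $|\cJ_rY-Y|\le Cr$. Define
\[
\cE_r=\iint_{h(x)>h(z)}J_r(x,z)\,[h(x)-h(z)]\,\min\bigl(Y(z)-Y(x),m\bigr)\wrt\mu(x)\wrt\mu(z).
\]

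\begin{lemma}\label{l: entropy}
For large $t$ the following hold:
\begin{enumerate}
\item[(i)] $\int hY\wrt\mu\ge ct$;
\item[(ii)] $\int_0^\infty\cE_r\,r^{-2}\wrt r\ge c\,(m/t)\log\log t$.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (i) we use the averaging argument of T.~Coulhon and L.~Saloff-Coste \cite{CS1}. Define $\tilde h(g)=\int_{B_{R_0}(go)}h\wrt\mu$ on $G$. By \eqref{f: orbit}, $\nm{\tilde h}$ is comparable to $1$. Let $S=\{g:d(go,o)\le3R_0\}$. Then $S^j$ contains $\{g:d(go,o)\le jR_0\}$, so its Haar measure is at least $c\e^{cj}$.

The local Poincar\'e inequality, \eqref{f: orbit} and \eqref{f: h} give $\nm{\tilde h(\cdot\,s)-\tilde h}\le C/t$ for $s$ in $S$. Hence, if $j$ is the integer part of a small multiple of $t$,
\[
\nm{\tilde h(\cdot\,\gamma)-\tilde h}\le\tfrac12\nm{\tilde h}\qquad\forall\gamma\in S^j .
\]
The average of $\tilde h(g\gamma)$ over $\gamma$ in $S^j$ is at most $a:=C\e^{-ct}$. Thus $\nm{(\tilde h-a)_+}\le\frac12\nm{\tilde h}$, and at least a third of the mass of $\tilde h$ lies in $\{\tilde h\le4a\}$. If $\tilde h(g)\le4a$, then $Y\ge ct-C$ on $B_{R_0}(go)$, by \eqref{f: h}. Now \eqref{f: orbit}, applied to $hY$, proves (i).

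Next we prove (ii). Let $\cE_r'$ be the integral that defines $\cE_r$, with $Y(z)-Y(x)$ in place of the minimum. By symmetry, and since $h-\cJ_rh=r^2t^{-2}\cJ_r(\eta-h)$,
\[
\cE'_r=-\int(h-\cJ_rh)\,Y\wrt\mu=\frac{r^2}{t^2}\int(h-\eta)\,\cJ_rY\wrt\mu\ge\frac{r^2}{t^2}\,(ct-C\log t-Cr).
\]
So $\cE'_r\ge c_1r^2/t$ if $r\le c_2t$ and $c_2$ is small.

Suppose that $m\le r\le c_2t$, and set $L=Ar\log(t/r)$. If $Y(z)-Y(x)>L$, then $d(x,z)>cL$. By Proposition~\ref{p: diffusive}~(ii), such pairs contribute at most $Cr\e^{-cL/r}$ to $\cE'_r$. For a large constant $A$ this is at most $Cr^3/t^2$, which is less than $c_1r^2/(2t)$ once $c_2$ is small enough. Since $L\ge m$, the other pairs contribute at most $(L/m)\cE_r$. Therefore
\[
\cE_r\ge c\,\frac mt\,\frac r{\log(t/r)}\qquad\forall r\in[\sqrt t,c_2t],
\]
and (ii) follows by integration.
\end{proof}

\subsection{A function with thin negative part}

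\begin{proposition}\label{p: block}
For every $\varepsilon>0$ there exist $\lambda>0$, a nonnegative $u$ in $C_c^\infty(M)$, and a decomposition $\cL^{1/2}u=k^++k^0-k^-$ into integrable functions, with $k^\pm\ge0$, such that
\begin{enumerate}
\item[(i)] $\nm{\nabla u}+\nm{\cL u}+\nm{k^-}+\lambda^{-1}\Vert k^0\Vert_2^2\le\varepsilon$;
\item[(ii)] $\nm{k^+}=1\le\nm{\cL^{1/2}u}$ and $\nm{(\cH_1k^+-\lambda/2)_+}\ge1/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a smooth concave function $\varphi$ on $[0,\infty)$ with $\varphi(s)=s$ for $s\le1/2$ and $\varphi(s)=1$ for $s\ge2$. Set $\varphi_a(s)=a\varphi(s/a)$. For $\beta>0$ let
\[
\beta_\pm=\beta\e^{\pm m},\qquad\Psi_\beta=\varphi_{\beta_+}-\varphi_{\beta_-},\qquad u_\beta=\Psi_\beta(h).
\]
The function $\Psi_\beta$ is nondecreasing and vanishes near $0$, and $\Psi_\beta'=1$ on $[2\beta_-,\beta_+/2]$. So $u_\beta$ is a nonnegative function in $C_c^\infty(M)$. We shall use the formula
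\begin{equation}\label{f: sqrt}
\cL^{1/2}u_\beta=\frac2\pi\int_0^\infty(u_\beta-\cJ_ru_\beta)\,\frac{\mathrm dr}{r^2}.
\end{equation}

\emph{Step 1: choice of $\beta$.} Set
\[
\gamma_\beta=\nm{\nabla u_\beta}+\nm{\cL u_\beta}+t^{-1}\nm{u_\beta},\qquad
\ell_\beta=\int_{h>\beta}\cL^{1/2}u_\beta\wrt\mu .
\]
For each $s>0$ we have $\int_0^\infty\Psi'_\beta(s)\wrt\beta/\beta=2m$ and $\int_0^\infty s|\Psi''_\beta(s)|\wrt\beta/\beta\le2$. By the chain rule and \eqref{f: h},
\[
\int_0^\infty\gamma_\beta\,\frac{\mathrm d\beta}\beta\le2m\Bigl(\nm{\nabla h}+\nm{\cL h}+\frac1t\Bigr)+2\int\frac{|\nabla h|^2}h\wrt\mu\le C\,\frac mt .
\]
On the other hand, by \eqref{f: sqrt} and the symmetry of $J_r$,
\[
\ell_\beta=\frac2\pi\int_0^\infty\iint_{h(x)>\beta\ge h(z)}J_r(x,z)\,[u_\beta(x)-u_\beta(z)]\wrt\mu(x)\wrt\mu(z)\,\frac{\mathrm dr}{r^2},
\]
and the integrand is nonnegative. If $p>q$ and $\max(q,p\e^{-m/2})\le\beta<p$, then $\Psi_\beta'=1$ on $[p/2,p]$, so $\Psi_\beta(p)-\Psi_\beta(q)\ge(p-q)/2$. This range of $\beta$ has logarithmic length $\min(\log(p/q),m/2)$. Hence, by Lemma~\ref{l: entropy}~(ii),
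\[
\int_0^\infty\ell_\beta\,\frac{\mathrm d\beta}\beta\ge c\int_0^\infty\cE_r\,\frac{\mathrm dr}{r^2}\ge c\,\frac mt\log\log t .
\]
Thus we may fix $\beta$ with $\ell_\beta>c\gamma_\beta\log\log t$. Write $u=u_\beta$, $\gamma=\gamma_\beta$, $k=\cL^{1/2}u$ and $F(\lambda)=\nm{(k-\lambda)_+}$. Since $u\ge\beta/2$ on $\{h>\beta\}$, this set has measure at most $2t\gamma/\beta$. Therefore, for large $t$,
\begin{equation}\label{f: gain}
F(\beta/t)\ge\ell_\beta-2\gamma\ge c\gamma\log\log t .
\end{equation}

\emph{Step 2: a lower bound for $k$.} Let $r\le t/2$. Since $h+r^2\cL h\ge(1-r^2/t^2)h$, we have $\cJ_rh\le(1+2r^2/t^2)h$. By Jensen's inequality and concavity,
\[
(1-\cJ_r)\varphi_{\beta_+}(h)\ge-2r^2t^{-2}\varphi_{\beta_+}(h)\ge-2r^2t^{-2}(u+\beta_-).
\]
By \eqref{f: h}, both $\varphi_{\beta_-}(h)$ and $|\cL\varphi_{\beta_-}(h)|$ are at most $C\beta_-$. Hence
\[
(1-\cJ_r)\varphi_{\beta_-}(h)\le C\beta_-\min(1,r^2).
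\]
For $r>t/2$ we just use $u-\cJ_ru\ge-\cJ_ru$. Then \eqref{f: sqrt} gives
\begin{equation}\label{f: thin}
k\ge-C\beta_--E,\qquad\text{where } E=\frac ut+\int_{t/2}^\infty\cJ_ru\,\frac{\mathrm dr}{r^2},\qquad\nm E\le3\gamma .
\end{equation}

\emph{Step 3: choice of $\lambda$.} Set $\lambda_j=\beta t^{-1-2j}$. The numbers $F(\lambda_j)$ increase with $j$. They are at least $\gamma$ by \eqref{f: gain}, and at most $\nm k\le Ct\gamma$ by \eqref{f: moment}. So there is $j\le C\log t$ with $F(\lambda_{j+1})\le2F(\lambda_j)$. Write $\lambda=\lambda_j$ and $\lambda'=\lambda_{j+1}=\lambda/t^2$, and set
\[
k^+=(k-\lambda')_+,\qquad k^-=(-k-\lambda')_+,\qquad k^0=k-k^++k^- .
\]
For large $t$, $\lambda'$ exceeds $C\beta_-=C\beta\e^{-\sqrt t}$. Hence $\nm{k^-}\le3\gamma$ by \eqref{f: thin}. Also $\Vert k^0\Vert_2^2\le\lambda'\nm k\le C\lambda\gamma/t$.

Now divide $u$, $\lambda$, $\lambda'$ and the related quantities by $\nm{k^+}$. Then $\nm{k^+}=1$ and $F(\lambda)\ge1/2$, and $\gamma\le C/\log\log t$ by \eqref{f: gain}. This gives (i) for large $t$. Finally, \eqref{f: moment} applied to $u-\cH_1u$ shows that $\nm{k-\cH_1k}\le C\nm{\cL u}\le1/4$. Since $\cH_1k\le\cH_1k^++\lambda/2$,
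\[
\nm{(\cH_1k^+-\lambda/2)_+}\ge\nm{(\cH_1k-\lambda)_+}\ge F(\lambda)-\tfrac14\ge\tfrac14 ,
\]
which completes the proof of (ii).
\end{proof}

\section{Manifolds of exponential growth}\label{s: exp}

\subsection{Random fields}
Let $\Omega$ be a probability space. For a map $V$ from $M$ to $L^1(\Omega)$ write $[V]=\sup_x\BE|V(x)|$. We call $V$ a \emph{tame field} if it is smooth and $[\cL^jV]<\infty$ for all $j\ge0$. By elliptic estimates, a tame field has a version with smooth sample paths, and $[\nabla V]$ is controlled by finitely many of the numbers $[\cL^jV]$. The operators $\cH_\tau$ commute with $\cL$ on tame fields and do not increase $[\,\cdot\,]$. Hence $\sup_\tau[\nabla\cH_\tau V]<\infty$, and \eqref{f: subord} defines tame fields $\cL^{1/2}\cP_tV$.

\begin{lemma}\label{l: commutator}
For each tame field $V$ there is a constant $C_V$ such that, for all $w$ in $C_c^\infty(M)$,
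\[
\BE\,\Bigl\Vert\sup_{t\ge0}\bigl|\cL^{1/2}\cP_t(wV)-w\,\cL^{1/2}\cP_tV\bigr|\Bigr\Vert_1\le C_V\,\nm w^{1/2}\bigl(\nm{\nabla w}+\nm{\cL w}\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
By Duhamel's formula,
\[
w\cH_\tau V-\cH_\tau(wV)=\int_0^\tau\cH_{\tau-s}\bigl(\cL w\,\cH_sV-2\langle\nabla w,\nabla\cH_sV\rangle\bigr)\wrt s .
\]
So the expected $L^1$ norm of the left hand side is at most $C_V\tau(\nm{\nabla w}+\nm{\cL w})$. It is also at most $2[V]\nm w$. Insert the smaller bound in \eqref{f: subord}.
\end{proof}

\begin{lemma}\label{l: field}
Assume \eqref{f: incl}, and that $M$ has exponential growth. There exists $c_0$ in $(0,1)$ with the following property. For every $\varepsilon>0$ there is a tame field $U$ such that $f=1+\cL^{1/2}U$ satisfies $[\nabla U]+[\cL f]\le\varepsilon$ and
\[
\BE f(x)=1,\qquad\BE|f(x)|\le1+\varepsilon,\qquad\BE|f(x)|^{1/2}\le1-c_0\qquad\forall x\in M.
\]
\end{lemma}

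\begin{proof}
Apply Proposition~\ref{p: block} with a small parameter $\varepsilon'$. Let $\Pi$ be a Poisson process on $G$ with intensity $\lambda\wrt g$. For $v$ in $L^1(M)$ define
\[
Z_v(x)=\frac1\lambda\sum_{g\in\Pi}\cH_2v(g^{-1}x)-(\cH_2v)^\sharp(x).
\]
By \eqref{f: sharp},
\[
\BE Z_v(x)=0,\qquad[Z_v]\le C\nm v,\qquad\BE Z_v(x)^2=\lambda^{-1}\bigl((\cH_2v)^2\bigr)^\sharp(x)\le C\lambda^{-1}\Vert v\Vert_2^2 .
\]
The map $v\mapsto Z_v$ commutes with $\cH_\tau$, hence with $\cL$ and $\cL^{1/2}$. Set $U=Z_u/C_\sharp$. This field is tame, and $[\nabla U]\le C\nm{\nabla u}$ by (b) and \eqref{f: sharp}. Similarly,
\[
[\cL f]\le C\nm{\cL^{1/2}\cH_1\cL u}\le C\nm{\cL u}.
\]
Let $f^+=1+Z_{k^+}/C_\sharp$. Then $f^+\ge0$ by \eqref{f: sharp}, $\BE f^+=\BE f=1$, and $[f-f^+]\le C\sqrt{\varepsilon'}$. So it suffices to show that $\BE f^+(x)^{1/2}\le1-2c_0$, with $c_0$ independent of $x$ and $\varepsilon'$.

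By the parabolic Harnack inequality, $\cH_2k^+(y)\ge2c_1\cH_1k^+(z)$ whenever $d(y,z)<R_0$. Hence
\[
\bigl(\cH_2k^+(y)-c_1\lambda\bigr)_+\ge c\int_{B_{R_0}(y)}(\cH_1k^+-\lambda/2)_+\wrt\mu .
\]
Let $S=\{g:\cH_2k^+(g^{-1}x)>c_1\lambda\}$ and $I=\int_S\cH_2k^+(g^{-1}x)\wrt g$. By \eqref{f: orbit} and Proposition~\ref{p: block}~(ii), $I\ge c$. By \eqref{f: sharp}, $\lambda|S|\le C$. The contributions of $S$ and of $G\setminus S$ to $Z_{k^+}(x)$ are independent and centred, and the first equals $-I$ with probability $\e^{-\lambda|S|}$. Thus $\BE|f^+(x)-1|\ge c$. By the Cauchy--Schwarz inequality,
\[
c^2\le\BE\bigl(f^+(x)^{1/2}-1\bigr)^2\;\BE\bigl(f^+(x)^{1/2}+1\bigr)^2\le8\,\bigl(1-\BE f^+(x)^{1/2}\bigr),
\]
as required.
\end{proof}

\subsection{Failure of the Fefferman--Stein theorem}

\begin{theorem}\label{t: exp}
If $M$ has exponential growth, then $\huR\neq\huP$.
\end{theorem}

\begin{proof}
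Suppose that the two spaces agree. Then \eqref{f: incl} holds, and
\begin{equation}\label{f: reverse}
\nm{\cP_*\cL^{1/2}u}\le C\bigl(\nm{\cL^{1/2}u}+\nm{\nabla u}\bigr)\qquad\forall u\in C_c^\infty(M).
\end{equation}
Fix positive integers $J$ and $L$, and set $\nu=JL$. Constants denoted by $C$ will not depend on them. Let $U_1,\dots,U_\nu$ be independent fields given by Lemma~\ref{l: field}, with parameters $\varepsilon_j\le1/(2\nu)$, and let $f_j=1+\cL^{1/2}U_j$. Let $w_0$ be a nonnegative function in $C_c^\infty(M)$ with integral $1$. Set
\[
w_j=w_0f_1\cdots f_j,\qquad u=\sum_{j=1}^\nu w_{j-1}U_j,\qquad E_j=\cL^{1/2}(w_{j-1}U_j)-(w_j-w_{j-1}).
\]
Write $\en\cdot$ for the expected $L^1(M)$ norm, and $\delta_j=\en{\nabla w_j}+\en{\cL w_j}$. By independence $\en{w_j}\le2$. The Leibniz rule and Lemma~\ref{l: commutator} give
\[
\en{\cL w_j}+\en{\nabla(w_{j-1}U_j)}\le2\varepsilon_j+C_{U_j}\delta_{j-1},\qquad\en{E_j}\le C_{U_j}\delta_{j-1}^{1/2}.
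\]
Moreover $\en{\nabla w_j}\le C\en{\cL w_j}^{1/2}$, by Proposition~\ref{p: diffusive}~(i). So $\delta_j$ is as small as we wish if first $\varepsilon_j$ is small, and then $\delta_{j-1}$ is small in terms of $U_j$. We can also make $\delta_0$ as small as we wish. Indeed, by \eqref{f: moment} the function of Proposition~\ref{p: block} has integral at least $c/\varepsilon$, and we may normalise it.

We therefore choose the data backwards. For $j=\nu,\nu-1,\dots,1$, we choose a time $s_j$, then $\varepsilon_j$ and $U_j$, and then an upper bound for $\delta_{j-1}$. We choose $w_0$ last. In this way we can arrange that, for all $j$ and all $i>j$,
\[
\frac{[U_i]}{s_j}\le\frac1{\nu^2},\qquad s_j\bigl(\delta_j^{1/2}+\delta_0^{1/2}\bigr)\le\frac1\nu,\qquad\en{E_j}\le\frac1{\nu^2},\qquad\en{\nabla(w_{j-1}U_j)}\le\frac2\nu .
\]
Then $\en{\nabla u}\le2$, and $\en{\cL^{1/2}u}\le4$ because $\cL^{1/2}u=w_\nu-w_0+\sum_jE_j$. Almost surely $u$ is in $C_c^\infty(M)$, so \eqref{f: reverse} gives $\en{\cP_*\cL^{1/2}u}\le C$. Now
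\[
\cP_{s_j}\cL^{1/2}u-(w_j-w_0)=(\cP_{s_j}-1)(w_j-w_0)+\sum_{i\le j}\cP_{s_j}E_i+\sum_{i>j}\cL^{1/2}\cP_{s_j}(w_{i-1}U_i).
\]
By \eqref{f: moment} and the inequality $\nm{\cP_sw-w}\le s\nm{\cL^{1/2}w}$, each of the three terms on the right has norm at most $C/\nu$. Summing these errors over $j$, we obtain
\begin{equation}\label{f: maxbound}
\bigl\Vert\max_j|w_j|\bigr\Vert\le C .
\end{equation}

On the other hand, let $a_i=|w_{iL}(x)|$ for $i=1,\dots,J$. By independence, $\BE a_i\ge w_0(x)$, and $\BE\sqrt{a_ia_j}\le2(1-c_0)^Lw_0(x)$ for $i<j$. Since
\[
\max_ia_i\ge\sum_ia_i-\sum_{i<j}\sqrt{a_ia_j},
\]
the left hand side of \eqref{f: maxbound} is at least $J-J^2(1-c_0)^L$. Taking $J$ large, and then $L$ large, we reach a contradiction.
\end{proof}

\section{Manifolds of polynomial growth}\label{s: poly}

\subsection{Nilpotent groups}
Let $N$ be a simply connected nilpotent Lie group, and let $X_1,\dots,X_q$ be left invariant vector fields that generate its Lie algebra $\frn$. Set $\cL_N=-\sum X_\alpha^2$ and $\nm{\nabla_Nv}=\sum\nm{X_\alpha v}$, and denote by $\cH^N_s$ and $\cP^N_t$ the associated semigroups. A \emph{monomial of degree $j$} is a product of $j$ elements of $\frn$. Part (ii) of the next lemma is an instance of transference \cite{CW2}; compare \cite{DJ}.

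\begin{lemma}\label{l: nil}
Suppose that $v$ is smooth and that $v$ and all its left invariant derivatives are integrable. The following hold:
\begin{enumerate}
\item[(i)] $\nm{v-\cH_s^Nv}\le Cs^{1/2}\nm{\nabla_Nv}$, and $\nm{D\cH^N_sv}\le C_D\,s^{(1-j)/2}\nm{\nabla_Nv}$ if $s\ge1$ and $D$ is a monomial of degree $j\ge1$;
\item[(ii)] $\nm{\cP_*^N\cL_N^{1/2}v}\le C\bigl(\nm{\cL_N^{1/2}v}+\nm{\nabla_Nv}\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the free nilpotent group with generators $Z_1,\dots,Z_q$ and the same step as $N$. It is stratified. Let $\varpi:\Gamma\to N$ be the homomorphism that sends $Z_\alpha$ to $X_\alpha$, and let $\kappa_s$ be the heat kernel of $\Delta=-\sum Z_\alpha^2$. Then
\[
\cH_s^Nv(y)=\int_\Gamma v(y\varpi(z))\,\kappa_s(z)\wrt z,\qquad\nm{v(\cdot\,\varpi(z))-v}\le|z|\,\nm{\nabla_Nv},
\]
where $|z|$ is the Carnot--Carath\'eodory norm. The first estimate in (i) follows. If $D$ is a product of $j$ of the fields $X_\alpha$, then $D\cH_s^Nv$ is given by the same formula, with $\kappa_s$ replaced by a right invariant derivative of order $j$. That function has integral zero and first moment $Cs^{(1-j)/2}$. This proves the second estimate for such $D$ and all $s>0$. A general monomial of degree $j$ is a linear combination of such products of length at least $j$, and (i) follows.

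To prove (ii), let $V_y(z)=v(y\varpi(z))$ and $\phi_R=\phi\circ\delta_{1/R}$. Here $\phi$ is a nonzero nonnegative function in $C_c^\infty(\Gamma)$, and $\delta_r$ are the dilations of $\Gamma$. Apply Theorem~\ref{t: known}~(iv) to $\Delta^{1/2}(\phi_RV_y)$, integrate over $y$ in $N$, and divide by $\nm{\phi_R}$. The proof of Lemma~\ref{l: commutator} applies on $\Gamma$, with integration over $N$ in place of $\BE$. It shows that moving $\phi_R$ outside the operators produces errors of order $R^{-1/2}$. The remaining terms are those in (ii), because Haar measure on $N$ is right invariant. Now let $R$ tend to infinity.
\end{proof}

\subsection{Homogenisation}
From now on $M$ has polynomial growth. By (c) and (d), $G$ is unimodular and has polynomial growth. By Theorem~\ref{t: known}~(ii), $G$ acts properly and cocompactly on a simply connected nilpotent group $N$, by maps $g\cdot y=n_g\,k_g(y)$. The automorphisms $k_g$ form a dense subgroup of a compact group $K$. We give $N$ a left invariant, $K$-invariant Riemannian metric, so that the action is isometric.

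\begin{lemma}\label{l: homog}
There exist a smooth equivariant map $\Phi:M\to N$, generators $X_1,\dots,X_q$ of $\frn$, and an operator
\[
\cI v=v\circ\Phi+\sum_Da_D\,(Dv)\circ\Phi
\]
such that
\[
\cL\cI v-\cI\cL_Nv=\sum_{D'}a'_{D'}\,(D'v)\circ\Phi\qquad\forall v\in C^\infty(N).
\]
Both sums are finite, the monomials $D$ have degree $1$ or $2$, the monomials $D'$ have degree $3$ or $4$, and the coefficients are smooth and bounded, with bounded derivatives.
\end{lemma}

\begin{proof}
Choose a nonnegative $\chi$ in $C_c^\infty(M)$ with $\chi^\sharp=1$. Define $\Phi(x)$ to be the solution $y$ of
\[
\int_G\log\bigl(y^{-1}(g\cdot e)\bigr)\,\chi(g^{-1}x)\wrt g=0 .
\]
This is the nilpotent centre of mass, as in \cite{BK}. By the Baker--Campbell--Hausdorff formula the equation is triangular with respect to the lower central series. So it has a unique solution, which is smooth and equivariant in $x$. Both actions are proper and cocompact, hence $\Phi$ is a quasi-isometry.

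We work with functions and forms on $M$ that take values in tensor powers of $\frn$, on which $G$ acts through $k_g$. Equivariant ones are bounded, together with their derivatives. Let $\delta=-\operatorname{div}$. Since $G$ is unimodular, $\int\chi\,\delta\alpha\wrt\mu=0$ for every invariant scalar $1$-form $\alpha$. Hence $\cL$ is symmetric on equivariant functions for the inner product $\int\langle\xi,\xi'\rangle\chi\wrt\mu$. By Rellich's theorem it has compact resolvent, and its kernel consists of the $K$-invariant constants. Let $\overline f$ be the projection of $f$ on this kernel, that is, its average with respect to $\chi\wrt\mu$ and to $K$. Then $\cL\xi=f$ has a smooth equivariant solution if and only if $\overline f=0$. Also $\overline{\delta\alpha}=0$ for every equivariant $1$-form $\alpha$.

Let $\omega=\Phi^{-1}\mathrm d\Phi$, an equivariant $\frn$-valued $1$-form. We regard tensors as left invariant operators on $N$. For a tensor valued function $\xi$, the chain rule shows that $\cL$ maps $x\mapsto(\xi(x)v)(\Phi(x))$ to $x\mapsto(\Lambda\xi(x)v)(\Phi(x))$, where
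\[
\Lambda\xi=\delta(\mathrm d\xi+\omega\xi)-\langle\omega,\mathrm d\xi+\omega\xi\rangle .
\]
Here products are tensor products, and $\langle\cdot,\cdot\rangle$ contracts the form indices. We take $\xi=1+\xi_1+\xi_2$, with $\xi_j$ of degree $j$, and let $\cI$ be the corresponding operator.

Choose $\xi_1$ with $\cL\xi_1=-\delta\omega$, and set $\theta=\omega+\mathrm d\xi_1$. The term of degree $1$ in $\Lambda\xi$ is $\delta\theta=0$. Since $\langle\omega,\theta\rangle=\langle\theta,\theta\rangle+\delta(\xi_1\theta)$, the term of degree $2$ is
\[
\cL\xi_2+\delta(\omega\xi_1-\xi_1\theta)-\langle\theta,\theta\rangle .
\]
We can choose $\xi_2$ so that this equals the constant $-Q$, where $Q=\overline{\langle\theta,\theta\rangle}$. The tensor $Q$ is symmetric and nonnegative, so $Q=\sum X_\alpha\otimes X_\alpha$ for some $X_\alpha$ in $\frn$. Then $\Lambda\xi-\xi\cL_N$ contains only terms of degree $3$ and $4$.

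It remains to show that the $X_\alpha$ generate $\frn$. Let $\ell$ be a linear form that vanishes on $[\frn,\frn]$ and on every $X_\alpha$. Then $Q(\ell,\ell)=0$, so $\ell(\theta)=0$ on $M$. Now $\ell(\theta)$ is the differential of $\ell(\log\Phi)+\ell(\xi_1)$, so $\ell(\log\Phi)$ is bounded. Since $\ell\circ\log$ is a homomorphism and $\Phi$ is a quasi-isometry, $\ell=0$. Thus the $X_\alpha$ span $\frn$ modulo $[\frn,\frn]$, which suffices because $\frn$ is nilpotent.
\end{proof}

\begin{proposition}\label{p: smooth}
For every $u$ in $\cD$,
\[
\nm{\cP_*\cL^{1/2}u}\le C\bigl(\nm{\cL^{1/2}u}+\nm{\nabla u}+\nm{\cL u}\bigr).
\]
\end{proposition}

\begin{proof}
Fix a large $R$, and let $\varrho$ be the restriction of the product measure on $M\times N$ to the set where $d_N(\Phi(x),y)<R$. Its marginals are comparable to $\mu$ and to Haar measure. For functions $F$ on $M$ and $F'$ on $N$, write
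\[
\operatorname{dist}(F,F')=\int|F(x)-F'(y)|\wrt\varrho(x,y).
\]
Take a nonnegative $\zeta$ in $C_c^\infty(N)$ that equals $1$ on the ball of radius $R$ about the identity. Let $v(y)$ be the mean of $u$ with respect to the measure $\zeta(\Phi(x)^{-1}y)\wrt\mu(x)$, and write $v_s=\cH^N_sv$ and $A=\nm{\nabla u}$. Then $v$ is smooth and integrable. The local Poincar\'e inequality gives
\[
\operatorname{dist}(u,v)\le CA,\qquad\nm{Dv}\le C_DA
\]
for all monomials $D$ of positive degree. By the Sobolev embedding on balls of $N$ and Lemmas~\ref{l: nil}~(i) and~\ref{l: homog}, for $s\ge1$,
\begin{equation}\label{f: errors}
\operatorname{dist}(\cI v_s,v_s)\le CA,\qquad\nm{(\partial_s+\cL)\cI v_s}\le CA/s .
\end{equation}

Let $\tau\ge1$ and $S=\tau^{2/3}$. By Lemma~\ref{l: nil}~(i), both $\nm{v-v_S}$ and $\nm{v_\tau-v_{S+\tau}}$ are at most $CAS^{1/2}$. Hence $\nm{u-\cI v_S}\le CAS^{1/2}$. By Duhamel's formula and \eqref{f: errors},
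\[
\nm{\cH_\tau\cI v_S-\cI v_{S+\tau}}\le CA\tau/S.
\]
Combining these estimates with the first one in \eqref{f: errors}, we get $\operatorname{dist}(\cH_\tau u,v_\tau)\le CA\tau^{1/3}$. For $\tau\le1$ we have $\nm{u-\cH_\tau u}+\nm{v-v_\tau}\le C\tau(A+\nm{\cL u})$. Thus
\[
\operatorname{dist}(u-\cH_\tau u,\,v-v_\tau)\le C\min(\tau,\tau^{1/3})\,\bigl(A+\nm{\cL u}\bigr)\qquad\forall\tau>0 .
\]
The right hand side is integrable against $\tau^{-3/2}\wrt\tau$. By \eqref{f: subord}, on $M$ and on $N$,
\[
\int\sup_{t\ge0}\bigl|\cP_t\cL^{1/2}u(x)-\cP^N_t\cL_N^{1/2}v(y)\bigr|\wrt\varrho(x,y)\le C\bigl(A+\nm{\cL u}\bigr).
\]
The case $t=0$ bounds $\nm{\cL_N^{1/2}v}$ by the right hand side of the required inequality. Lemma~\ref{l: nil}~(ii) then bounds $\nm{\cP^N_*\cL_N^{1/2}v}$, and the last display bounds $\nm{\cP_*\cL^{1/2}u}$.
\end{proof}

\subsection{The Riesz--Hardy space}

\begin{theorem}\label{t: poly}
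If $M$ has polynomial growth, then $\huR$, $\huH$ and $\huP$ all agree with the Coifman--Weiss Hardy space of $M$.
\end{theorem}

\begin{proof}
Since $\Phi$ is a quasi-isometry, Theorem~\ref{t: known}~(iii) applies, and we need only prove that $\huR\subseteq\huP$. Let $f$ be in $\huR$, and define $u$ by \eqref{f: potential}, so that $|\nabla u|$ is integrable.

First we show that
\begin{equation}\label{f: gradient}
\nm{\nabla\cH_Tu}\le C\nm{\nabla u}\qquad\forall T\ge1 .
\end{equation}
Let $\rho=\sqrt T$. Write $u_\rho(x)$ for the mean of $u$ on $B_\rho(x)$, and $A_j(z)$ for the mean of $|\nabla u|$ on $B_{2^{j+1}\rho}(z)$. Then
\[
\nabla\cH_Tu(x)=\int\nabla_xp_T(x,z)\,[u(z)-u_\rho(x)]\wrt\mu(z).
\]
By doubling and the Poincar\'e inequality, if $d(x,z)\le2^j\rho$, then
\[
|u(z)-u_\rho(x)|\le|u(z)-u_\rho(z)|+C2^{Cj}\rho A_j(z),
\]
and $\rho^{-1}\nm{u-u_\rho}+\nm{A_j}\le C\nm{\nabla u}$. Integrating first in $x$ over dyadic annuli about $z$, and using \eqref{f: CD}, we obtain \eqref{f: gradient}.

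By \eqref{f: potential}, for $T>0$,
\begin{equation}\label{f: difference}
u-\cH_Tu=\frac1{\sqrt\pi}\int_0^\infty\bigl[\tau^{-1/2}-\mathbf 1_{(T,\infty)}(\tau)\,(\tau-T)^{-1/2}\bigr]\,\cH_\tau f\wrt\tau ,
\end{equation}
and the function in brackets is integrable. So, for $T>1$, the function $w=\cH_1u-\cH_Tu$ is in $\cD$, and $\cL^{1/2}w=\cH_1f-\cH_Tf$. Moreover $\nm{\cL w}\le C\nm f$, and $\nm{\nabla w}\le C\nm{\cR f}$ by \eqref{f: gradient}. Proposition~\ref{p: smooth} gives
\[
\nm{\cP_*(\cH_1f-\cH_Tf)}\le C\bigl(\nm f+\nm{\cR f}\bigr).
\]
As $T\to\infty$, $\cH_Tf$ tends to $0$ uniformly. By Fatou's lemma, $\cP_*\cH_1f$ is integrable. Also, by \eqref{f: moment},
\[
\Bigl\Vert\sup_{t\ge1}|\cP_t(f-\cH_1f)|\Bigr\Vert_1\le\int_1^\infty\nm{\cL^{1/2}\cP_t(f-\cH_1f)}\wrt t\le C\nm f\int_1^\infty\frac{\mathrm dt}{t^3}.
\]
Hence $\sup_{t\ge1}|\cP_tf|$ is integrable.

It remains to treat $t\le1$. By \eqref{f: difference},
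\[
(\tau_0+\cL)^{-1/2}f-(u-\cH_1u)=\int_0^\infty\psi(\tau)\,\cH_\tau f\wrt\tau,
\]
where $\psi$ is integrable and $\psi(\tau)=O(\tau^{1/2})$ at $0$. By (b), the right hand side has integrable gradient. So does $u-\cH_1u$, by \eqref{f: gradient}. Therefore $|\nabla(\tau_0+\cL)^{-1/2}f|$ is integrable, and Theorem~\ref{t: known}~(i) shows that $\sup_{t\le1}|\cP_tf|$ is integrable.
\end{proof}

\begin{corollary}\label{c: dichotomy}
Let $M$ be a noncompact homogeneous Riemannian manifold, or an infinite Galois covering of a closed manifold whose deck group is linear or elementary amenable. The following are equivalent:
\begin{enumerate}
\item[(i)] $\huR=\huP$;
\item[(ii)] $\huR=\huH=\huP$, and this space admits the Coifman--Weiss atomic decomposition;
\item[(iii)] $M$ has polynomial growth.
\end{enumerate}
\end{corollary}

\begin{proof}
Connected Lie groups \cite{Gu,Je}, and finitely generated groups that are linear \cite{Ti} or elementary amenable \cite{Ch}, have either polynomial or exponential growth. By (c) and (d), the same is true of $M$. Now apply Theorems~\ref{t: exp} and~\ref{t: poly}.
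\end{proof}

\begin{remark}\label{r: intermediate}
Proposition~\ref{p: diffusive} makes no assumption on the growth. Its proof shows that if $\huR=\huP$, then Brownian motion is diffusive: its expected displacement at time $\tau$ is at most $C\sqrt\tau$. So the only cocompact manifolds for which \eqref{f: FS} remains undecided have both intermediate growth and diffusive Brownian motion. We do not know whether such manifolds exist. See \cite{EO} for algebraic consequences of related conditions on random walks.
\end{remark}

\end{document}
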